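\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bO}{\mathbb O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\hatW}{\widehat W}
\newcommand{\bc}{\mathbf c}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\sfh}{\mathsf h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
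\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Lisse and rational principal W-algebras]{Finite cells in affine Weyl groups and the classification\\ of lisse and rational principal W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple Lie algebra, we determine all non-critical levels at which the simple principal W-algebra is lisse ($C_2$-cofinite), and all those at which it is rational. A rational level above the critical one gives an affine Weyl group with two marked two-sided cells, which are exchanged by Feigin--Frenkel duality. The W-algebra is lisse exactly when the lower of these cells is finite, and rational exactly when the two cells are finite and equal. In particular, we obtain infinite families of simple lisse non-rational vertex operator algebras in every type other than $A_n$ and $B_2$, together with the full list of rational principal W-algebras outside the minimal series. The main tool is the positivity of the heat kernel of the affine Weyl group in the Kazhdan--Lusztig basis.
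\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\fg$ be a simple Lie algebra of rank $n$, with Weyl group $W$, root lattice $Q$, coroot lattice $Q^\vee$, dual Coxeter number $h^\vee$ and lacing number $r$. We regard roots and coroots as vectors in one Euclidean space $E$, in which long roots have squared length $2$. Fix a level $k$ with $\kappa:=k+h^\vee\ne0$. Drinfeld--Sokolov reduction turns the affine vertex algebra $V^k$ into the principal W-algebra $\cW^k=\cW^k(\fg)$. We write $L_k$ and $\cW_k$ for their simple quotients.

A vertex operator algebra $V$ is \emph{lisse} if $V/C_2(V)$ is finite-dimensional, and \emph{rational} if its $\Z_{\geqslant0}$-graded modules are completely reducible. Arakawa \cite{A15a,A15b} proved that $\cW_k$ has both properties at the non-degenerate admissible levels, which give the \emph{minimal series} of \cite{FKW}. Other examples are known, so one would like to find all levels with either property.

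The character of $\cW_k$ is a sum over an affine Weyl group, whose coefficients are values of inverse Kazhdan--Lusztig polynomials. On the subregular cell such values were computed in \cite{BKK} and by Krylov and Suzuki \cite{KS}. They are quasi-polynomial on the cell of any very distinguished nilpotent element \cite[Appendix~B]{KS}, and \cite[\S1.2]{KS} proposes that cells govern the modules and the modular properties of the associated vertex algebras. We show that for principal W-algebras cells decide both classification problems.

\begin{defn}
Let $\kappa=p/q$ with $p,q$ coprime positive integers. Put
\[
Y:=Q\cap\kappa Q^\vee,\qquad \hatW:=Y\rtimes W .
\]
Thus $Y=pQ^\vee$ if $\gcd(q,r)=1$, and $Y=pQ$ otherwise. Accordingly, $Y$ is the root lattice of $\fg^\sharp:=\fg^\vee$ or of $\fg^\sharp:=\fg$. The group $\hatW$ is an affine Weyl group acting on $E$. Let $\cA$ be its open fundamental alcove. For $a\in\overline\cA$, let $w_a$ be the longest element of the stabilizer $\hatW_a$.
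\end{defn}

Lusztig \cite{L4} constructed a bijection between the two-sided cells of $\hatW$ and the nilpotent orbits of $\fg^\sharp$. The finite cells correspond to the \emph{distinguished} orbits, those which meet no proper Levi subalgebra.

\begin{defn}\label{def:cells}
Let $a,b\in\overline\cA$ be the points conjugate under $\hatW$ to $\rho$ and to $\kappa\rho^\vee$. Let $\bc_+$ and $\bc_-$ be the two-sided cells of $w_a$ and $w_b$, and let $\bO_+$ and $\bO_-$ be the corresponding orbits.
\end{defn}

\subsection{Main results of the paper}

\begin{thm}\label{thm:main}
If $\kappa\notin\Q_{>0}$, then $\cW_k$ is neither lisse nor rational. If $\kappa\in\Q_{>0}$, then one of the orbits $\bO_\pm$ lies in the closure of the other. Let $\bO$ be the smaller one.
\begin{enumerate}[(1)]
\item $\cW_k$ is lisse if and only if it has finitely many simple modules, and this holds if and only if $\bO$ is distinguished.
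\item $\cW_k$ is rational if and only if $\bO$ is distinguished and $\bO_+=\bO_-$.
\end{enumerate}
\end{thm}

The minimal series is the case where both orbits are regular. To list the other cases we use Feigin--Frenkel duality, which lets us assume that $\gcd(q,r)=1$, and that $p\leqslant q$ if $\fg$ is simply-laced.

\begin{cor}\label{cor:table}
Under these assumptions on the coprime pair $(p,q)$, the classification is as follows.
\begin{center}\small\upshape
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|>{\raggedright\arraybackslash}p{6.6cm}|>{\raggedright\arraybackslash}p{6.9cm}|}
\hline
$\fg$ & lisse & rational, outside the minimal series\\ \hline
$A_n$ & $p>n$ & none\\ \hline
$B_n$ & $p>q\geqslant n+2$; or $p<q$, with $p$ even and $p>n$, or with $p$ odd and $3p\geqslant2n+3$ & $q-p\in\{1,2\}$ and $n+2\leqslant q\leqslant2n-1$\\ \hline
$C_n$ & $m:=\min(2p-1,q)$ satisfies $m>n$ and $m\ne2n-1$ & $q=2p-1$ and $n<q\leqslant2n-3$\\ \hline
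$D_n$ & $p>n$; or $p$ even, $2n/3<p\leqslant n$, $p\ne n-1$ & $q=p+1$, $p$ even, $n\leqslant p\leqslant2n-4$\\ \hline
$E_6$ & $p\in\{6,7\}$ or $p\geqslant9$ & $p,q$ both in one of $[6,7]$, $[9,11]$\\ \hline
$E_7$ & $p\in\{6,8\}$ or $p\geqslant10$ & $p,q$ both in one of $[10,11]$, $[12,13]$, $[14,17]$\\ \hline
$E_8$ & $p=6$ or $p\geqslant9$ & $p,q$ both in one of $[10,11]$, $[12,13]$, $[15,17]$, $[18,19]$, $[20,23]$, $[24,29]$\\ \hline
$F_4$ & $p\geqslant3$, $q\geqslant5$, and $q=5$ if $p=4$ & $(3,5)$, $(5,7)$; or $p\in\{6,7,8\}$, $q\in\{9,11\}$\\ \hline
$G_2$ & $p\geqslant2$ and $q\geqslant4$ & $(2,5)$, $(3,4)$, $(3,5)$\\ \hline
\end{tabular}
\end{center}
\end{cor}

The orbit $\bO$ also determines the size of $\cW_k$. Put $\langle x,y\rangle:=(x,y)/\kappa$ and $|x|^2:=\langle x,x\rangle$. Pairing with $Y$ by $\langle\ ,\ \rangle$ identifies $E$ with a real Cartan subalgebra of $\fg^\sharp$. For a module $M$, put $\chi_M(t):=\tr_Me^{-2\pi L_0/t}$. We write $f\asymp g$ if $f/g$ stays between two positive constants as $t\to\infty$.

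\begin{thm}\label{thm:growth}
Suppose that $\bO$ is distinguished, and let $\sfh\in E$ be the neutral element of an $\mathfrak{sl}_2$-triple for $\bO$. Then $\chi_{\cW_k}(t)\asymp e^{\pi tc_{\mathrm{eff}}/12}$, where $c_{\mathrm{eff}}=n-3|\sfh|^2$.
\end{thm}

\begin{example}
For $\fg=G_2$ and $\kappa=2/5$ both orbits are subregular, the central charge is $c=-66/5$, and $c_{\mathrm{eff}}=6/5$. This agrees with \cite{MPS}, where this algebra is identified with the $S_3$-orbifold of three copies of the $(2,5)$ Virasoro minimal model. For $\kappa=2/7$ the orbit $\bO_-$ becomes regular, and we get a lisse non-rational algebra with $c=-50$. For $\fg=E_8$ and $\kappa=20/23$ we get a rational algebra with $c=-3164/23$ and $c_{\mathrm{eff}}=28/23$. These are the invariants of the sporadic $\cW(2,8)$ model in \cite{ES}.
\end{example}

\subsection{Applications and relation to earlier work}
Rational principal W-algebras outside the minimal series were found in \cite{KaL,CFL,MPS} through isomorphisms with other vertex algebras, and the classification problem is raised in \cite{CFL}. Corollary~\ref{cor:table} shows that each $\fg$ has only finitely many such algebras. They include the levels $\kappa=p/(p+1)$ with $5h^\vee/6-1\leqslant p\leqslant h^\vee-2$ in types $D_4$, $E_6$, $E_7$, $E_8$, where rationality was conjectured by Arakawa, Creutzig and Kawasetsu \cite[Conjecture~3]{ACK}.

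Lisse W-algebras at non-admissible levels were predicted from four-dimensional field theory in \cite{XY}, and logarithmic modules for them in \cite{Xie}. Adamovi\'c and Vukorepa \cite{AV} constructed a lisse non-rational principal W-algebra of type $D_4$; see \cite{Log} for minimal W-algebras of type $D$. By Corollary~\ref{cor:table}, every $\fg$ other than $A_n$ and $B_2$ has infinitely many lisse non-rational levels.

Shan, Yan and Zhao \cite{SYZ1,SYZ2} introduced the cell $\bc_+$ at integer levels, and conjectured that it controls the associated variety and the modules of $L_k$. Proposition~\ref{prop:modules} below is a W-algebra counterpart of their conjecture on modules and of the one in \cite[\S1.2]{KS}. Adamovi\'c, Dai and Sun \cite{ADS} recently classified the quasi-lisse $L_k$, type by type. Together with \cite{A15a} and Lemma~\ref{lem:Delta}, their theorem would also show that $\cW_k$ is lisse when $\bO$ is distinguished. We do not use it.

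\subsection{Structure of the paper}
In \S\ref{sec:prelim} we collect the results that we quote. In \S\ref{sec:vacuum} we locate the vacuum module in a left cell. In \S\ref{sec:heat} we compute the growth of characters on a finite cell and prove Theorem~\ref{thm:growth}. The two parts of Theorem~\ref{thm:main} are proved in \S\ref{sec:lisse} and \S\ref{sec:rational}. Finally, in \S\ref{sec:explicit} we compute the orbits $\bO_\pm$ and deduce Corollary~\ref{cor:table}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Unless stated otherwise, $\kappa=p/q>0$. We use the following notation:
\begin{itemize}
\item $\fh=\fh^*=E\otimes\C$. The weight and coweight lattices are $P$ and $P^\vee$, and $P_+$ is the set of dominant weights. The sign character of $W$ is $\epsilon$.
\item For a root $\alpha$, put $r_\alpha:=2/(\alpha,\alpha)$ and $q_\alpha:=q/\gcd(q,r_\alpha)$. The \emph{walls} of $\hatW$ are the hyperplanes $(\cdot,\alpha)=m\kappa q_\alpha$ with $m\in\Z$.
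\item $N_+$ and $N_-$ are the numbers of walls through $\rho$ and through $\kappa\rho^\vee$.
\item $C_w=\sum_yP_{y,w}(1)y$ is the Kazhdan--Lusztig basis of $\R[\hatW]$, and $\xi_w$ is the dual basis of functionals. Up to sign, $\xi_w(y)$ is the value at $1$ of an inverse Kazhdan--Lusztig polynomial. We write $Z\geqslant0$ if $\xi_w(Z)\geqslant0$ for all $w$.
\item $M'$ is the contragredient of a module $M$, and $[M]$ is its class in the completed Grothendieck group. Simple modules are always $\Z_{\geqslant0}$-graded.
\end{itemize}

\subsection{Cells}
The following facts are in \cite{L2,L4} unless another reference is given.
\begin{enumerate}[(C1)]
\item If $Z,Z'\geqslant0$, then $ZZ'\geqslant0$. We have $x\leqslant_Ly$ if and only if $\xi_x(ZC_y)\ne0$ for some $Z$, and one can then take $Z\geqslant0$. The same holds for $\leqslant_R$ and $\leqslant_{LR}$. For $a\in\overline\cA$, we have $w\leqslant_Lw_a$ if and only if $w$ is longest in $w\hatW_a$. The corresponding $C_w$ form a basis of $\R[\hatW]C_{w_a}$.
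\item If $x\leqslant_Ly$ and $x\sim_{LR}y$, then $x\sim_Ly$, and likewise on the right.
\item There are finitely many left cells. A left cell and a right cell in the same two-sided cell $\bc$ intersect. The elements $w\in\bc$ which are shortest in $Ww$ form a right cell \cite{LX}.
\item Lusztig's bijection takes $\leqslant_{LR}$ to the closure order \cite{Bez}. If $e$ lies in the orbit attached to the cell of $w_a$, then its Springer fiber $\cB_e$ has dimension $\ell(w_a)$, and its Springer representation is the truncated induction $j_{\hatW_a}^W(\sgn)$.
\end{enumerate}
In particular, $\dim\cB_e=N_\pm$ for $e\in\bO_\pm$.

\begin{lemma}\label{lem:Hcell}
If the intersection of some left cell and some right cell of $\bc$ is finite, then $\bc$ is finite.
\end{lemma}
\begin{proof}
Choose one element in each such intersection. We work in Lusztig's ring $J$, whose basis $t_w$ has non-negative structure constants. Given $u\in\bc$, we can take $x,y$ among the chosen elements so that $t_{x^{-1}}t_xt_ut_yt_{y^{-1}}$ contains $t_u$, and $t_xt_ut_y$ is supported on the given finite intersection. So $t_u$ occurs in one of finitely many products $t_{x^{-1}}t_zt_{y^{-1}}$.
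\end{proof}

Now let $\bc$ be finite, with orbit $\bO_\bc\ni e$ and neutral element $\sfh_\bc\in E$. Let $M_\bc$ be the complex left $\hatW$-module with basis $\{C_w\}_{w\in\bc}$, a subquotient of $\C[\hatW]$. Let $G^\sharp$ be the simply connected group of $\fg^\sharp$.
\begin{enumerate}[(C1)]
\setcounter{enumi}{4}
\item A direct sum of copies of $M_\bc$ is a direct sum of modules $M(s,\psi)$, each of which occurs. Here $s\in G^\sharp$ is a semisimple element centralizing $e$, necessarily of finite order. We write $\cB_e^{Z(s)}$ for the Springer fiber of $e$ in the centralizer $Z(s)$, and $\psi$ is an irreducible representation of $\pi_0(Z(s,e))$ occurring in its cohomology. After conjugating $s$ into the maximal torus, $M(s,\psi)$ has the same composition factors as
\[
\sgn\otimes\operatorname{Ind}_{Y\rtimes W_s}^{\hatW}\big(s\otimes H^*(\cB_e^{Z(s)})_\psi\big),
\]
where $W_s$ acts trivially on $H^0$.
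\end{enumerate}
Indeed, the cell module of the extended affine Weyl group is pulled back from the regular representation of the semisimple algebra $J_\bc\otimes\C$. The simple modules of this algebra pull back to the standard modules of the generic Hecke algebra \cite[Theorems~4.2 and~4.8]{L4}. Specializing traces and using \cite{Kato} gives (C5).

For rational $x\in E$, let $\fg^\sharp_{x\geqslant1}$ be the sum of the eigenspaces of $\ad x$ with eigenvalues $\geqslant1$. The theory of optimal cocharacters \cite{Kempf,Pre} gives the following.
\begin{enumerate}[(C1)]
\setcounter{enumi}{5}
\item If $\bO_\bc$ meets $\fg^\sharp_{x\geqslant1}$, then $|x|\geqslant|\sfh_\bc/2|$, with equality only for $x\in W\sfh_\bc/2$.
\end{enumerate}
Every orbit in $\overline{\bO}_\bc$ meets $\fg^\sharp_{\sfh_\bc/2\geqslant1}$. Hence $\bc'<_{LR}\bc$ implies $|\sfh_{\bc'}|<|\sfh_\bc|$.

\subsection{Representations of the W-algebra}
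For $x\in\fh^*$, let $M(x)$ and $L(x)$ be the Verma module and the simple module of $\widehat\fg$ with highest weight $x-\rho+k\Lambda_0$. For $\nu\in P_+$, let $V^k(\nu)$ be the Weyl module. We call $x$ \emph{antidominant} if $(x,\alpha^\vee)\notin\Z_{>0}$ for all positive roots $\alpha$ of $\fg$. We use the following facts.\footnote{Conventions in the references differ by the diagram automorphism $-w_0$, which preserves all our data.}
\begin{enumerate}[(W1)]
\item \cite{A07} We have $\cW^k_0=\C$ and $\cW^k_1=0$. The Zhu algebra and the $C_2$-algebra of $\cW^k$ are both $\C[\fh]^W$. So the simple modules are the quotients $\bL(x)$ of Verma modules $\bM(x)$, for $x\in\fh^*/W$. We have $\tr_{\bM(x)}e^{2\pi i\tau(L_0-c/24)}=e^{\pi i\tau|x|^2}\eta(\tau)^{-n}$. The Miura map embeds $\cW^k$ in the Heisenberg vertex algebra $\pi_\fh$, whose Fock modules have the classes $[\bM(x)]$.
\item \cite{A15a,AF} The Drinfeld--Sokolov functor $H$ is exact on $\fg[t]$-integrable modules, $H(V^k)=\cW^k$, and
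\begin{equation}\label{eq:weyl}
[H(V^k(\nu))]=\sum_{u\in W}\epsilon(u)[\bM(u(\nu+\rho)-\kappa\rho^\vee)].
\end{equation}
(For irrational $\kappa$ this comes from a resolution by Fock modules. It extends to all $\kappa\neq0$, since the modules $H(V^k(\nu))$ form a flat family and traces on their weight spaces are regular in $\kappa$.) In particular the weights of $H(V^k(\nu))$ lie in $\Delta(\nu)+\Z_{\geqslant0}$, where
\[
\Delta(\nu):=\frac{(\nu,\nu+2\rho)}{2\kappa}-(\nu,\rho^\vee).
\]
\item \cite[\S7.6]{A07} There is an exact functor $H_-$ on the category $\mathcal O$ of level $k$, with $H_-(M(x))=\bM(x)$. It sends $L(x)$ to $\bL(x)$ if $x$ is antidominant, and to $0$ otherwise.
\item For antidominant $x$, the module $\bL(x)$ is an $H(L_k)$-module if and only if $L(x)$ is an $L_k$-module. This holds because reduction commutes with taking Zhu algebras \cite[Theorem~8.1]{A15b}, while the simple Whittaker module and the simple Verma module of $\fg$ with a given central character have the same annihilator.
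\item \cite{FF,ACL} $\cW^k(\fg)\simeq\cW^{\check k}(\fg^\vee)$ when $r\kappa\check\kappa=1$. The homothety $x\mapsto x/(\kappa\sqrt r)$ identifies the groups $\hatW$ and the forms $\langle\ ,\ \rangle$ on the two sides, and it exchanges $\bc_+$ with $\bc_-$.
\end{enumerate}

\subsection{The character formula}\label{sec:char}
Let $a\in P\cap\overline\cA$ and $b\in\kappa P^\vee\cap\overline\cA$ be arbitrary. Choose $\sigma\in W$ such that $b+\varepsilon\sigma^{-1}\rho^\vee\in\cA$ for small $\varepsilon>0$. The map $\lambda\mapsto\sigma(\lambda-b)$ identifies the Coxeter group $\hatW$ with the integral Weyl group of $M(\sigma(a-b))$, and the highest weight of this module is dominant. Put
\[
L_w:=L(\sigma(wa-b)),\qquad\bL_w:=\bL(wa-b),\qquad\hatW^{b,a}:=\{w:w\leqslant_Lw_a,\ w\leqslant_Rw_b\}.
\]
By \cite[Theorem~1.1]{KT}, we have $[L_w]=\sum_y\xi_w(y)[M(\sigma(ya-b))]$ for $w\leqslant_Lw_a$. For other $w$ this sum vanishes. The finite integral roots correspond to the walls through $b$, so for $w\leqslant_Lw_a$ the weight $\sigma(wa-b)$ is antidominant exactly when $w\in\hatW^{b,a}$. Using (W3), we obtain for every functional $\xi$ on $\R[\hatW]$ that
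\begin{align}
\sum_y\xi(y)[M(\sigma(ya-b))]&=\sum_{w\leqslant_Lw_a}\xi(C_w)[L_w],\label{eq:affchar}\\
\sum_y\xi(y)[\bM(ya-b)]&=\sum_{w\in\hatW^{b,a}}\xi(C_w)[\bL_w].\label{eq:Wchar}
\end{align}
The modules $\bL_w$ with $w\in\hatW^{b,a}$ are pairwise distinct, since $W$-conjugate antidominant weights which are congruent modulo $Q$ coincide. We call this set of modules a \emph{linkage class}. By (W3) and the linkage principle for $\widehat\fg$, if one composition factor of some $\bM(x)$ lies in it, then all do.

\section{The cell of the vacuum module}\label{sec:vacuum}

\subsection{Small levels}
\begin{defn}
The pair $(\fg,\kappa)$ is \emph{small} if $\kappa\leqslant1/r$ in types $A$, $C$, $D$, $E$, if $\kappa<1$ in type $B$, and if $\kappa<1/\sqrt r$ in types $F_4$ and $G_2$.
\end{defn}
Of two pairs related by (W5), at least one is small. So it suffices to prove our theorems for small pairs.

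\begin{lemma}\label{lem:Delta}
Let $(\fg,\kappa)$ be small and let $0\ne\nu\in Q\cap P_+$. Then $\Delta(\nu)>0$. If $\Delta(\nu)=1$, then $\bO_+$ is either regular or not distinguished.
\end{lemma}
\begin{proof}
We use the orbits computed in \S\ref{sec:explicit}, whose computation does not depend on this lemma.

If $\kappa\leqslant1/r$, then $\rho/\kappa-\rho^\vee$ is dominant, so $\Delta(\nu)\geqslant(\nu,\nu)/2\kappa\geqslant1/r\kappa\geqslant1$. Equality forces $\kappa=1/r$, and then $\bO_+=0$.

In type $B_n$ the coordinates $\nu_1\geqslant\dots\geqslant\nu_n\geqslant0$ are integers, and
\[
\Delta(\nu)=\frac1{2\kappa}\sum_i(\nu_i^2-\nu_i)+(\kappa^{-1}-1)(\nu,\rho^\vee)>0.
\]
If $\Delta(\nu)=1$, then $\nu=(1^j,0^{n-j})$, $q=p+1$ and $p=n+(n-1)+\dots+(n-j+1)$. For $j\geqslant3$ we get $p\geqslant2n$, so $\bO_+$ is regular. For $j=2$ it has Jordan type $(2n-1,1,1)$, and for $j=1$ it has type $(n,n)$ or $(n,n,1)$. These are not distinguished.

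On the fundamental weights, $\Delta$ takes the values $6/\kappa-8$, $9/\kappa-11$, $12/\kappa-15$, $18/\kappa-21$ in type $F_4$, and $2/\kappa-3$, $4/\kappa-5$ in type $G_2$. In each list the first value is positive and the others exceed $1$. For nonzero dominant $\nu,\nu'$ we have $\Delta(\nu+\nu')-\Delta(\nu)-\Delta(\nu')=(\nu,\nu')/\kappa>1$. So $\Delta(\nu)>0$, and $\Delta(\nu)=1$ forces $\kappa=2/3$ in type $F_4$ and $\kappa=1/2$ in type $G_2$. Then $N_+=7$, respectively $N_+=3$, and $\bO_+$ is not distinguished.
\end{proof}

\subsection{Simplicity of the reduction}
The next statement is the principal case of a conjecture of \cite{KRW}.

\begin{prop}\label{prop:simple}
Let $\kappa\neq0$ be any complex number. If $H(L_k)\ne0$, then $H(L_k)=\cW_k$.
\end{prop}
\begin{proof}
Put $X:=H((V^k)')$. It has the same character as $\cW^k$. For $\kappa\in\Q_{>0}$ this follows from (W2), and otherwise $V^k$ is simple \cite{GK}, hence self-dual. The submodule $H(L_k)\subset X$ is generated by the line $X_0$. A nonzero $\phi\in X'_0$ is killed by $L_{-1}$, because $X'_1=0$. By \cite{Li94} it defines a module map $\cW^k\to X'$. Its kernel $\cI$ is an ideal, and $\phi(u_{(m)}X)=0$ for all $u\in\cI$ and $m\in\Z$. We claim that $\cI=0$.

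Let $\mathcal D\supset V^k$ be the algebra of chiral differential operators on a group $G$ with Lie algebra $\fg$. The vertex algebra $H(\mathcal D)\supset\cW^k$ is simple, since its associated scheme is smooth, connected and symplectic \cite{A18,AM}. The invariant integral on $\mathcal D_0=\C[G]$ is a $\fg[t]$-invariant vector in the graded dual of $\mathcal D$. It gives a map $\mathcal D\to(V^k)'$ extending the canonical map $V^k\to(V^k)'$. Applying $H$, we get a $\cW^k$-linear map $f\colon H(\mathcal D)\to X$ with $\phi(f(1))\ne0$. By skew-symmetry, the vectors $u_{(m)}z$ with $u\in\cI$ and $z\in H(\mathcal D)$ span the ideal of $H(\mathcal D)$ generated by $\cI$. This ideal is killed by $\phi\circ f$, so it is zero.

Thus $X'\simeq\cW^k$, by comparing characters. So $H(L_k)$ is the submodule of $(\cW^k)'$ generated in weight $0$, which is $\cW_k$.
\end{proof}

For $\kappa\notin\Q_{>0}$ it follows that $\cW_k=\cW^k$, which has infinitely many simple modules. A lisse or rational vertex operator algebra has finitely many \cite{Zhu,DLM}. This proves the first assertion of Theorem~\ref{thm:main}.

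\subsection{Locating the vacuum}\label{sec:locate}
For the rest of this section $(\fg,\kappa)$ is small and $a,b$ are as in Definition~\ref{def:cells}. Let $\Gamma$ be the left cell of $w_a$. Let $v$ be the longest element with $va=\rho$, so that $[L_k]=\sum_y\xi_v(y)[M(ya)]$.

\begin{lemma}\label{lem:v}
We have $v\in\Gamma$.
\end{lemma}
\begin{proof}
Identify $\R[\hatW]C_{w_a}$ with the span of $\{e^\lambda:\lambda\in\hatW a\}$ by $yC_{w_a}\mapsto e^{ya}$. By (C3), some $w\in\Gamma$ is shortest in $Ww$. Then $\xi_w$ is anti-invariant under $W$, and $\xi_w(e^{wa})=1$. So $wa=\nu+\rho$ with $\nu\in P_+$. Multiply by the character of the simple $\fg$-module of highest weight $\nu$ and discard the terms outside $\hatW a$. This operator commutes with $\hatW$, so it is right multiplication by some $Z$.

The element $C_v$ is $e^\rho$ plus a combination of $e^{ya}$ with $y<v$ in the Bruhat order and $ya\ne\rho$. Such a point $ya$ is strictly closer than $\rho$ to every point of $\cA$. No $W$-regular weight is closer than $\rho$ to $\varepsilon\rho^\vee$, so $ya$ is fixed by a reflection in $W$. Therefore $\xi_w(e^{ya}Z)=0$. The Weyl character formula now gives $\xi_w(C_vZ)=\xi_w(e^\rho Z)=1$. Hence $w\leqslant_Rv\leqslant_Lw_a$, and (C2) applies.
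\end{proof}

Choose $g\in\hatW$ with $gb=\kappa\rho^\vee$. Since $\bM(gya-\kappa\rho^\vee)=\bM(ya-b)$, formula \eqref{eq:Wchar} gives, for all $Z\in\R[\hatW]$,
\begin{equation}\label{eq:translate}
\sum_y\xi_v(yZ)[\bM(ya-\kappa\rho^\vee)]=\sum_{w\in\hatW^{b,a}}\xi_v(gC_wZ)[\bL_w].
\end{equation}
The functional $\xi_v$ is anti-invariant under $W$ on the left. So by \eqref{eq:weyl} the left side is a locally finite combination of the classes $[H(V^k(\nu))]$ with $\nu\in Q\cap P_+$. For $Z=1$ it equals $[H(L_k)]$.

\begin{prop}\label{prop:vacuum}
We have $\cW_k=H(L_k)=\bL_{w_1}$ for some $w_1\in\Gamma\cap\hatW^{b,a}$. In particular, $\bO_+\subset\overline\bO_-$.
\end{prop}
\begin{proof}
The maximal ideal of $V^k$ has an exhaustive filtration by quotients of modules $V^k(\nu)$ with $0\neq\nu\in Q\cap P_+$. By Lemma~\ref{lem:Delta} its reduction has no vector of weight $0$. So $H(L_k)\ne0$, and Proposition~\ref{prop:simple} applies. By \eqref{eq:translate}, there is $w_1\in\hatW^{b,a}$ such that
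\begin{equation}\label{eq:delta}
\xi_v(gC_w)=\delta_{w,w_1}\qquad(w\in\hatW^{b,a}).
\end{equation}
Thus $v\leqslant_Lw_1\leqslant_Lw_a$, and $w_1\in\Gamma$ by Lemma~\ref{lem:v}. Since $w_1\leqslant_Rw_b$, we get $\bc_+\leqslant_{LR}\bc_-$.
\end{proof}

\begin{prop}\label{prop:leftcell}
Let $w,w'\in\hatW^{b,a}$ with $w\leqslant_Lw'$. If $\bL_w$ is a $\cW_k$-module, then so is $\bL_{w'}$.
\end{prop}
\begin{proof}
We use twisting functors, as in \cite{A04}. Let $M$ be an $L_k$-module in category $\mathcal O$. Let $s$ be a simple reflection of $\widehat\fg$, with Chevalley generators $e_s,f_s$. Let $M^0$ and $M^1$ be the cokernel and the kernel of $M\to M[f_s^{-1}]$, twisted by the automorphism $s$. They lie in category $\mathcal O$, and $[M^0]-[M^1]$ is obtained from $[M]$ by the substitution $[M(x)]\mapsto[M(sx)]$.

The modes of the maximal ideal of $V^k$ span a space stable under $\ad\widehat\fg$. Each mode is a sum of monomials of bounded degree, so $\ad e_s$ and $\ad f_s$ are locally nilpotent on this space. It is therefore stable under $s$, and it annihilates $M[f_s^{-1}]$. So $M^0$ and $M^1$ are $L_k$-modules.

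By (W4) and Proposition~\ref{prop:vacuum}, $L_w$ is an $L_k$-module. Iterating the construction, we see that for every $z\in\hatW$ the class $\sum_y\xi_w(zy)[M(\sigma(ya-b))]$ is a difference of classes of $L_k$-modules. By \eqref{eq:affchar} it contains $[L_{w'}]$ with coefficient $\xi_w(zC_{w'})$, which is nonzero for some $z$. Now apply (W4) again.
\end{proof}

\begin{cor}\label{cor:finite}
Suppose that $\cW_k$ has finitely many simple modules. If $w\in\hatW^{b,a}$ and $\bL_w$ is a $\cW_k$-module, then the two-sided cell of $w$ is finite. In particular, $\bc_+$ is finite.
\end{cor}
\begin{proof}
The elements $w'$ with $w'\sim_Lw$ and $w'\sim_Rw$ lie in $\hatW^{b,a}$ and give distinct $\cW_k$-modules. Apply Lemma~\ref{lem:Hcell}.
\end{proof}

\section{Growth of characters on a finite cell}\label{sec:heat}

\subsection{The heat kernel}
In this section $a,b$ are arbitrary points of $\overline\cA$, and $E$ carries the Lebesgue measure of $\langle\ ,\ \rangle$. For $t>0$, put $K_t(x):=t^{-n/2}e^{-\pi|x|^2/t}$ and
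\[
\Theta(a,b;t):=\sum_{y\in\hatW}K_t(ya-b)\,y=\sum_w\Theta_w(a,b;t)\,C_w .
\]

To justify rearranging such sums, note that $\sum_yP_{y,w}(1)\leqslant2^{\ell(w)}$, and that $|\xi_w(y)|\leqslant e^{O(\ell(y))}$ uniformly in $w$. For the second bound, $\xi_w(y)$ is a coefficient in the numerator of an irreducible affine character of regular integral highest weight, at a depth $O(\ell(y)^2)$. The coefficients at depth $d$ are bounded by a partition function of size $e^{O(\sqrt d)}$. So all the sums and products below converge absolutely.

When $a\in P$, $b\in\kappa P^\vee$ and $w\in\hatW^{b,a}$, formula \eqref{eq:Wchar} and the identity $\eta(i/t)=\sqrt t\,\eta(it)$ give
\begin{equation}\label{eq:chi}
e^{\pi c/12t}\chi_{\bL_w}(t)=\Theta_w(a,b;t)\,\eta(it)^{-n}.
\end{equation}

\begin{lemma}\label{lem:heat}
\begin{enumerate}[(a)]
\item $\Theta(a,b;t+t')=\int_\cA\Theta(a',b;t)\Theta(a,a';t')\,da'$.
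\item $\Theta(a,b;t)\geqslant0$.
\item If $w\leqslant_Lw_a$, then $\Theta_w(a,a';1)>0$ for almost all $a'\in\cA$. If $w\leqslant_Rw_b$, then $\Theta_w(b',b;1)>0$ for almost all $b'\in\cA$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the identity $K_t*K_{t'}=K_{t+t'}$, with $E$ cut into alcoves.

For (b), if $a\in P\cap\cA$ and $b\in\kappa P^\vee\cap\cA$, then $\hatW^{b,a}=\hatW$, and \eqref{eq:chi} shows that every $\Theta_w(a,b;t)$ is positive. Apply this at a level $p'/q'$ with $\gcd(q',r)=\gcd(q,r)$. Its affine Weyl group is $\hatW$ rescaled by $p'/p$. We obtain (b) for all $t$ and all $a\in\frac p{p'}P\cap\cA$, $b\in\frac p{q'}P^\vee\cap\cA$. These pairs become dense as $p',q'\to\infty$, and (b) follows by continuity.

For (c), we have $e^{\pi|a'|^2}\Theta_w(a,a';1)=\sum_{\lambda\in\hatW a}m_\lambda e^{-\pi|\lambda|^2}e^{2\pi\langle\lambda,a'\rangle}$ with $m_{wa}=1$. This is an entire function of $a'$. It is nonzero, since on $iE$ it is an absolutely convergent trigonometric series with a nonzero coefficient. With (b), this proves the first claim. The second follows from $\Theta_w(a,b;t)=\Theta_{w^{-1}}(b,a;t)$.
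\end{proof}

\begin{lemma}\label{lem:bottom}
Let $\bc$ be a finite cell. As $t\to\infty$, the operator $e^{\pi t|\sfh_\bc|^2/4}\,\Theta(a,b;t)$ on $M_\bc$ converges, uniformly in $(a,b)\in\overline\cA\times\overline\cA$, to a continuous function which is not identically zero.
\end{lemma}
\begin{proof}
Let $M=M(s,\psi)$ be as in (C5). Acting on $M$, the function $\Theta(a,b;t)$ is the integral kernel on $\cA$ of convolution with $K_t$ on $\hatW$-equivariant functions $E\to M$.

Write the unipotent part of the action of $\gamma\in Y$ as $e^{N(\gamma)}$, and extend $N$ linearly to $E$. For $x\in E$, let $M_x$ be the generalized eigenspace of $Y$ for the character $e^{2\pi i\langle x,\cdot\rangle}$. It is nonzero only for a discrete set of rational $x$. A $Y$-equivariant function has a Fourier expansion in the functions
\[
f_{x,m}(a)=e^{2\pi i\langle x,a\rangle+N(a)}m,\qquad m\in M_x .
\]
For fixed $x$, convolution with $K_t$ acts on these as $e^{-\pi t|x|^2}$ times a unipotent operator which is polynomial in $t$ and $x$. An element $u\in W$ sends $f_{x,m}$ to $f_{ux,um}$. So, by Poisson summation, $\Theta(a,b;t)$ is a rapidly convergent sum over $x\in E/W$ of kernels of rank $\dim M_x^{W_x}$, each equal to $e^{-\pi t|x|^2}$ times a polynomial in $t$. A term of rank one is a pure exponential.

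The number $\dim M_x^{W_x}$ depends only on the composition factors of $M$. Suppose it is nonzero. By (C5) we may conjugate $(s,e)$ so that $s=\exp(2\pi ix)$ modulo the center and $H^*(\cB_e^{Z(s)})$ contains the sign character of $W_x$. Let $P_x\subset Z(s)$ be the parabolic subgroup defined by $x$. By \cite{BM}, the sign-isotypic part is isomorphic to the cohomology of the fiber over $e$ of the moment map of $T^*(Z(s)/P_x)$. This fiber is then nonempty. The nilradical of $\operatorname{Lie}P_x$ lies in $\fg^\sharp_{x\geqslant1}$, so (C6) gives $|x|\geqslant|\sfh_\bc/2|$, with equality only on $W\sfh_\bc/2$.

Now take $x=\sfh_\bc/2$. A distinguished element is even, so $M_x\neq0$ only if $s$ is central. In that case the moment map is the Jacobson--Morozov resolution of $\overline\bO_\bc$, whose fiber over $e$ is a point. Hence $\dim M_x^{W_x}$ is $1$ if $s$ is central and $\psi$ is trivial, and $0$ otherwise. The lemma follows, because every $M(s,\psi)$ occurs in (C5).
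\end{proof}

\subsection{The growth estimate}
\begin{prop}\label{prop:growth}
Let $w$ lie in a finite cell $\bc$, with $w\leqslant_Lw_a$ and $w\leqslant_Rw_b$. Then there is $\delta>0$ such that
\[
\Theta_w(a,b;t)\geqslant\delta\,e^{-\pi t|\sfh_\bc|^2/4}\qquad(t\gg0).
\]
If moreover $w_a\in\bc$, then $\Theta_w(a,b;t)\asymp e^{-\pi t|\sfh_\bc|^2/4}$.
\end{prop}
\begin{proof}
The matrix entries $k_{xy}(a',b';t):=\xi_x(\Theta(a',b';t)C_y)$, for $x,y\in\bc$, are non-negative. By Lemma~\ref{lem:bottom} we can fix $x,y$ for which $e^{\pi t|\sfh_\bc|^2/4}k_{xy}$ has a nonzero limit. Since $w\sim_{LR}x$, there are $Z,Z'\geqslant0$ in $\R[\hatW]$ with $\xi_w(ZC_xZ')>0$. We may replace them by $C_{w_b}Z$ and $Z'C_{w_a}$, because $C_{w_b}C_wC_{w_a}$ is a positive multiple of $C_w$. Then Lemma~\ref{lem:heat}(b),(c) provide continuous functions $\varphi,\varphi'\geqslant0$, positive almost everywhere, with
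\[
\Theta(b',b;1)\geqslant\varphi(b')Z,\qquad\Theta(a,a';1)\geqslant\varphi'(a')C_yZ'.
\]
Also $\Theta(a',b';t)C_y\geqslant k_{xy}(a',b';t)C_x$. Applying Lemma~\ref{lem:heat}(a) twice and using (C1), we get
\[
\Theta_w(a,b;t+2)\geqslant\xi_w(ZC_xZ')\iint_{\cA\times\cA}\varphi(b')\,k_{xy}(a',b';t)\,\varphi'(a')\,da'\,db'.
\]
This proves the lower bound. If $w_a\in\bc$, then $|\hatW_a|\,\Theta_w(a,b;t)=k_{w,w_a}(a,b;t)$, and Lemma~\ref{lem:bottom} gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We may assume that $(\fg,\kappa)$ is small. Combine Propositions~\ref{prop:vacuum} and~\ref{prop:growth} with \eqref{eq:chi} and $\eta(it)\asymp e^{-\pi t/12}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(1)}\label{sec:lisse}

The associated variety $X_{\cW_k}$ is a closed cone in $\fh/W$, and $\cW_k$ is lisse if and only if this cone is a point. Let $\fl\subset\fg$ be a standard Levi subalgebra, with center $\fz$ and simple factors $\fl_i$. The Miura map factors through $\pi_\fz\otimes\bigotimes_i\cW^{k_i}(\fl_i)$, where each shifted level is $\kappa$ or $r\kappa$ \cite{Gen}. On $C_2$-algebras it induces the inclusion $\C[\fh]^W\subset\C[\fh]^{W_\fl}$. We get a graded homomorphism to a simple vertex operator algebra,
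\[
\mu\colon\cW^k\longrightarrow B=B_\fl:=\pi_\fz\otimes\bigotimes_i\cW_{k_i}(\fl_i).
\]
Part (a) of the next proposition is an analogue of the Wakimoto criterion of \cite[\S2]{ADS}, with a different proof.

\begin{prop}\label{prop:miura}
Suppose that $s\in\fh$ has centralizer $\fl$ and that its image lies in $X_{\cW_k}$.
\begin{enumerate}[(a)]
\item The map $\mu$ induces an embedding $\cW_k\hookrightarrow B$.
\item There is a constant $C$ such that $\chi_B(t)\leqslant(1-e^{-2\pi/t})^{-nR}\,\chi_{\cW_k}\big((1+C/R)t\big)$ for all integers $R\geqslant1$ and all $t>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Adding the constants $(z,s)$ to the generators $z\in\fz$ of $\pi_\fz$ defines an automorphism of the vertex algebra $B$, which does not preserve the grading. Let $\phi$ be its composite with $\mu$, and put $A:=\phi(\cW^k)$. The weight $0$ component of $\phi(u)$ is the value at $s$ of the image of $u$ in $\C[\fh]^W$.

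We first show that
\begin{equation}\label{eq:dense}
B=A+B_{\geqslant m}\qquad\text{for all }m\geqslant1.
\end{equation}
Let $C_1(B)$ be the span of the vectors $\partial u$ and $u_{(-1)}u'$ with $u,u'\in B_{\geqslant1}$. Then $B_{\geqslant1}/C_1(B)$ is the cotangent space of $\operatorname{Spec}B/C_2(B)$ at the origin. The map $\fh/W_\fl\to\fh/W$ is \'etale at $s$, so $B=A+C_1(B)$. Now \eqref{eq:dense} is clear for $m=1$. If it holds for $m$, we can replace $u,u'$ by elements of $A$ congruent to them modulo $B_{\geqslant m}$. This changes $\partial u$ and $u_{(-1)}u'$ by elements of $B_{\geqslant m+1}$. Hence $C_1(B)\subset A+B_{\geqslant m+1}$, which gives \eqref{eq:dense} for $m+1$.

Call the lowest nonzero homogeneous component of a vector its \emph{initial term}. By \eqref{eq:dense}, every nonzero homogeneous vector of $B$ is the initial term of an element of $A$. So if $\cI$ is the maximal ideal of $\cW^k$, the initial terms of elements of $\phi(\cI)$ span a graded ideal of $B$. By the assumption on $s$, this ideal is zero in weight $0$. Since $B$ is simple, $\phi(\cI)=0$. This proves (a).

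For (b), take homogeneous strong generators $u_1,\dots,u_d$ of $B$, with $d\leqslant n$. Choose $v_i\in\cW_k$ such that $\phi(v_i)$ has initial term $u_i$, and let $C$ bound the weights of all components of the $v_i$. The associated graded of $B$ for Li's filtration is a commutative algebra generated by the $\partial^ju_i$ \cite{Li05}. Its standard monomials for a term order form a basis closed under taking divisors. Their normally ordered lifts form a basis of $B$.

Let $\mathcal M$ be the set of basis monomials involving only $\partial^ju_i$ with $j\geqslant R$. Every basis monomial is the product of an element of $\mathcal M$ and a monomial in the remaining $dR$ variables. Thus
\[
\chi_B(t)\leqslant(1-e^{-2\pi/t})^{-nR}\sum_{f\in\mathcal M}e^{-2\pi\operatorname{wt}(f)/t}.
\]
An element $f\in\mathcal M$ of weight $m$ has at most $m/R$ factors. Substituting $v_i$ for $u_i$ in $f$ gives a vector $\tilde f\in\cW_k$ whose components have weight at most $(1+C/R)m$. The initial term of $\phi(\tilde f)$ is $f$, so the vectors $\tilde f$ are linearly independent. Therefore the last sum is at most $\chi_{\cW_k}((1+C/R)t)$.
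\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We may assume that $(\fg,\kappa)$ is small, so that $\bO=\bO_+$ by Proposition~\ref{prop:vacuum}. If $\cW_k$ is lisse, it has finitely many simple modules. If it has finitely many simple modules, then $\bO$ is distinguished by Corollary~\ref{cor:finite}. In particular, Theorem~\ref{thm:growth} applies to every lisse simple principal W-algebra.

Suppose that $\bO$ is distinguished but $\cW_k$ is not lisse. Choose $s$ as in Proposition~\ref{prop:miura} with $\fl$ of minimal dimension. Then $\fz\neq0$. Each factor $\cW_{k_i}(\fl_i)$ is lisse. Otherwise part (a), applied to that factor, would embed $\cW_k$ in $B_{\fl'}$ for some $\fl'\subsetneq\fl$, and the center of $\fl'$ would map into $X_{\cW_k}$.

Each Heisenberg generator contributes a factor $\asymp t^{-1/2}e^{\pi t/12}$ to $\chi_B$. By Theorem~\ref{thm:growth}, there are constants $\beta,\beta'$ with
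\[
\chi_{\cW_k}(t)\asymp e^{\beta t},\qquad\chi_B(t)\asymp t^{-\dim\fz/2}e^{\beta't}.
\]
Letting $R\to\infty$ in Proposition~\ref{prop:miura}(b) gives $\beta'\leqslant\beta$. So $\chi_B/\chi_{\cW_k}\to0$, which contradicts the graded embedding $\cW_k\hookrightarrow B$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(2)}\label{sec:rational}

If $\cW_k$ is rational, it has finitely many simple modules, so it is lisse by part (1). We therefore assume throughout this section that $(\fg,\kappa)$ is small and $\cW_k$ is lisse. We keep the notation of \S\ref{sec:locate}, and call $\{\bL_w:w\in\hatW^{b,a}\}$ the \emph{vacuum class}.

\begin{prop}\label{prop:modules}
For $w\in\hatW^{b,a}$, the module $\bL_w$ is a $\cW_k$-module if and only if $w\in\Gamma$.
\end{prop}
\begin{proof}
If $w\in\Gamma$, apply Propositions~\ref{prop:vacuum} and~\ref{prop:leftcell}. Conversely, let $M=\bL_w$ be a $\cW_k$-module. The cell $\bc$ of $w$ satisfies $\bc\leqslant_{LR}\bc_+$, and it is finite by Corollary~\ref{cor:finite}. The space $M/C_2(M)$ is finite-dimensional \cite{ABD}, and it generates $\operatorname{gr}M$ over $\operatorname{gr}\cW_k$ \cite{Li05}. Hence $\chi_M=O(\chi_{\cW_k})$. By \eqref{eq:chi} and Proposition~\ref{prop:growth}, this forces $|\sfh_\bc|\geqslant|\sfh_{\bc_+}|$. So $\bc=\bc_+$ by the consequence of (C6) noted above, and $w\in\Gamma$ by (C2).
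\end{proof}

\subsection{When the two orbits coincide}

\begin{lemma}\label{lem:weights}
Suppose that $\bO_+=\bO_-$. Let $M$ be a $\cW_k$-module in the vacuum class whose weights are integers. Then its weights are non-negative and $M_1=0$.
\end{lemma}
\begin{proof}
Write $M=\bL_w$ with $w\in\Gamma\cap\hatW^{b,a}$. If $\bO_+$ is regular, then $\Gamma=\{1\}$ and $M=\cW_k$. Assume that it is not. Since $\bc_+=\bc_-$, fact (C2) gives $w\sim_Rw_b\sim_Rw_1$. Choose $Z\geqslant0$ with $\xi_{w_1}(C_wZ)>0$, and replace it by $ZC_{w_a}$. Then $C_wZ$ is a combination of the $C_x$ with $x\in\hatW^{b,a}$, so \eqref{eq:delta} gives
\[
\xi_v(gC_wZ)=\xi_{w_1}(C_wZ)\ne0.
\]
Thus $[M]$ occurs in \eqref{eq:translate}, and $M$ is a composition factor of $H(V^k(\nu))$ for some $\nu\in Q\cap P_+$. If $\nu=0$, we use $\cW^k_1=0$. Otherwise $\Delta(\nu)$ is an integer, which is at least $2$ by Lemma~\ref{lem:Delta}.
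\end{proof}

Let $\mathcal C$ be the category of generalized $\cW_k$-modules of finite length. It is braided monoidal with a right exact tensor product $\boxtimes$, and every $\Z_{\geqslant0}$-graded module is a sum of submodules lying in $\mathcal C$ \cite{H09}.

\begin{prop}\label{prop:rational}
If $\bO_+=\bO_-$, then $\cW_k$ is rational.
\end{prop}
\begin{proof}
Step 1. We show that $\cW_k$ is projective in $\mathcal C$. It is self-dual, being simple with no vectors of weight $1$ \cite{Li94}. It suffices to split every extension
\[
0\to M\to X\to\cW_k\to0
\]
with $M$ simple. We may assume that the weights of $M$ are integers.

If $M$ is in the vacuum class, then $X_1=0$ by Lemma~\ref{lem:weights}. A lift of the vacuum to $X_0$ is killed by $L_{-1}$, so it defines a splitting \cite{Li94}.

If $M$ is outside the vacuum class and has non-negative weights, then the vacuum lifts to an eigenvector of the Zhu algebra in $X_0$. This vector generates a quotient of $\bM(\rho-\kappa\rho^\vee)$, which does not have $M$ as a composition factor. So the extension splits.

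If $M$ has a negative weight, then so does $M'$, which is therefore outside the vacuum class. The lowest weight vector of $X'$ generates a quotient of the Verma module covering $M'$. It does not have $\cW_k$ as a composition factor, so the dual extension splits.

Step 2. We use a theorem of Etingof and Penneys \cite[Theorem~1.1]{EP}. In our braided category, it says that an indecomposable object $M$ is rigid provided that the unit is a direct summand of some $M''\boxtimes M$ and $\dim\operatorname{End}(M^{\boxtimes m})<m!$ for some $m$.

Let $M$ be simple. The evaluation map $M'\boxtimes M\to\cW_k$ is surjective, and it splits by Step 1. Since $\boxtimes$ is right exact and there are finitely many simple objects, the length of $M^{\boxtimes m}$ grows at most exponentially. So $M$ has a dual $M^*$. The functor $\Hom(M,-)\simeq\Hom(\cW_k,-\boxtimes M^*)$ preserves surjections, and hence $M$ is projective. Thus $\mathcal C$ is semisimple.
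\end{proof}

\subsection{When the two orbits differ}
For $u\in\cW^k$ and a module $M$, put $Z_M(u,\tau):=\tr_Mo(u)e^{2\pi i\tau(L_0-c/24)}$, where $o(u)$ is the weight-preserving mode. Write $Z_x:=Z_{\bM(x)}$. If $x\in E$ and $u$ has degree $d$ for Zhu's grading $L[0]$, then
\begin{equation}\label{eq:fourier}
Z_x(u,-1/\tau)=\tau^d\int_Ee^{-2\pi i\langle x,y\rangle}Z_y(u,\tau)\,dy .
\end{equation}
Indeed, by (W1) we may compute in Fock modules and let $u$ be a monomial in the square-bracket modes of $\pi_\fh$. The background charge is absorbed into the parameter $x$. By Wick's formula \cite{MT}, $\eta^nZ_x$ is $e^{\pi i\tau|x|^2}$ times a sum over partial pairings of products of Eisenstein series and linear forms in $x$. The Gaussian integral replaces $y$ by $x/\tau$ and adds $-1/(2\pi i\tau)$ to each contraction of weight two. This is exactly the modular anomaly of the Eisenstein series of weight two.

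\begin{prop}\label{prop:nonrational}
If $\cW_k$ is rational, then $\bO_+=\bO_-$.
\end{prop}
\begin{proof}
Write $[L_k]=\sum_{\lambda\in\hatW\rho}m(\lambda)[M(\lambda)]$. The function $m$ is anti-invariant under $W$. By Lemma~\ref{lem:v}, $m(ya)=\xi_v(yC_{w_a})$ is a matrix coefficient of $M_{\bc_+}$. So $m$ is a quasi-polynomial on each coset of $Y$, by (C5) and the argument of \cite[Appendix~B]{KS}. Its Fourier transform
\[
\widehat m(y):=\sum_\lambda m(\lambda)e^{-2\pi i\langle\lambda,y\rangle}
\]
is a tempered distribution with discrete support. It is anti-invariant under $\kappa Q^\vee\rtimes W$. Put
\[
\Pi(y):=\sum_{u\in W}\epsilon(u)e^{2\pi i(u\rho^\vee,y)}=\prod_{\alpha>0}2i\sin\pi(y,\alpha^\vee).
\]
By Proposition~\ref{prop:vacuum} we have $Z_{\cW_k}=\sum_\lambda m(\lambda)Z_{\lambda-\kappa\rho^\vee}$. Average this over $W$ and apply \eqref{eq:fourier}. Zhu's theorem \cite{Zhu} then gives
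\begin{equation}\label{eq:S}
\frac1{|W|}\int_E\Pi(y)\widehat m(y)Z_y(u,\tau)\,dy=\tau^{-d}Z_{\cW_k}(u,-1/\tau)=\sum_MS_MZ_M(u,\tau),
\end{equation}
where $M$ runs over the simple $\cW_k$-modules and the constants $S_M$ do not depend on $u$. Expand $\sum_MS_M[M]=\sum_{y\in\fh^*/W}s(y)[\bM(y)]$. The numbers $|y|^2$ occurring here are rational \cite{DLM}.

We claim that $\Pi\widehat m/|W|$ agrees with $\sum_ys(y)\delta_y$ on $W$-invariant functions, point by point. If not, consider the least value of $|y|^2$ at which they differ. Let $\varphi$ be the sum of the differences at the finitely many points with this value. In \eqref{eq:S}, take the coefficient of $e^{2\pi i\tau(|y|^2/2-n/24)}$, which is a polynomial in $\tau$, and then take its constant term. We find that $\varphi$ kills the image of $u$ in the Zhu algebra $\C[\fh]^W$. These images span that algebra, so $\varphi=0$. This proves the claim.

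By Huang's theorem \cite[\S5]{H08}, $S_{\cW_k}\neq0$. So the part of $\sum_MS_M[M]$ in the vacuum class is nonzero. Hence there is a point $y_0=\lambda_0-\kappa\rho^\vee$ with $\lambda_0\in\hatW\rho$, near which $\Pi\widehat m$ is a nonzero multiple of $\delta_{y_0}$.

We have $(y_0,\alpha^\vee)\in\Z$ if and only if $q_\alpha$ divides $(\rho^\vee,\alpha)$. So near $y_0$ the function $\Pi$ is a unit times a polynomial $\Pi_0$ which is homogeneous of degree $N_-$ in $y-y_0$. It follows that the part of $\widehat m$ supported at $y_0$ does not kill $\Pi_0$. On the other hand, this part is anti-invariant under the stabilizer of $y_0$ in $\kappa Q^\vee\rtimes W$. Each wall of $\hatW$ through $\lambda_0$ gives a root with $(y_0,\alpha)\in\kappa\Z$, so the stabilizer contains at least $N_+$ reflections. An anti-invariant functional therefore kills all polynomials of degree less than $N_+$.

We conclude that $N_-\geqslant N_+$, that is, $\dim\bO_-\leqslant\dim\bO_+$. Since $\bO_+\subset\overline\bO_-$, the orbits are equal.
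\end{proof}

Propositions~\ref{prop:rational} and~\ref{prop:nonrational} complete the proof of Theorem~\ref{thm:main}.

\section{Explicit description of the orbits}\label{sec:explicit}

We assume that $\gcd(q,r)=1$; the other case follows by (W5). Then $N_+$ counts the positive roots with $(\rho,\alpha)\in p\Z$, and $N_-$ counts those whose height is divisible by $q$. By Proposition~\ref{prop:vacuum}, the smaller orbit is $\bO_+$ if $(\fg,\kappa)$ is small, and $\bO_-$ otherwise. Corollary~\ref{cor:table} is read off from the following lists.

\subsection{When $\fg$ is simply-laced}
By \cite{SYZ1}, $\bO_+=\bO(p)$ and $\bO_-=\bO(q)$, where $\bO(m)$ is the dense orbit in $\{e:(\ad e)^{2m}=0\}$. These orbits increase with $m$ and are listed in \cite[\S2.1]{SYZ1}. The distinguished ones give the second column of the table; compare \cite[Corollary~1.2]{ADS}.

We have $\bO(p)=\bO(q)$ if and only if $N(p)=N(q)$, where $N(m)$ counts the positive roots of height divisible by $m$. In type $D_n$, $N(m)=n-1-\lfloor m/2\rfloor$ for $n\leqslant m\leqslant2n-2$, and $\bO(m)$ is not distinguished for odd $m\leqslant n$. In type $E$, for $6\leqslant m<h^\vee$, the maximal intervals of length greater than one on which $N$ is constant are those in the third column. The values of $N$ on them are $3,1$ for $E_6$, then $3,2,1$ for $E_7$, and $8,6,4,3,2,1$ for $E_8$.

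\subsection{When $\fg$ is of type B}
Here $\fg^\sharp=\mathfrak{sp}_{2n}$, and the distinguished orbits have distinct even parts. In suitable coordinates the walls are $z_i\pm z_j\in\Z$ and $z_i\in\Z$. The points $\rho$ and $\kappa\rho^\vee$ have coordinates $(i-\frac12)/p$ and $i/q$, for $1\leqslant i\leqslant n$.

We apply (C4), grouping the coordinates into classes modulo $\Z$ and sign. If the class of $0$ has size $l$, it gives a factor $W(B_l)$ of the stabilizer and the partition $(1^{2l})$. If the class of $\frac12$ has size $l$, it gives $W(D_l)$ and the partition $(2,1^{2l-2})$. Only one of these two classes occurs for each point. Any other class, of size $j$, gives a factor $S_j$. It corresponds to induction of orbits from a factor $\mathfrak{gl}_j$, which here adds $2$ to the first $j$ parts. The result is as follows.
\begin{itemize}
\item $\bO_-$ is regular for $q>2n$, equals $(q-1,2n+1-q)$ for $n<q<2n$, and begins with $(q,q)$ for $q\leqslant n$.
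\item For even $p$, the orbit $\bO_+$ is regular if $p\geqslant2n$, equals $(p,2n-p)$ if $n<p<2n$, and begins with $(p,p)$ if $p\leqslant n$.
\item For odd $p$, it is regular if $p\geqslant2n-1$, and equals $(p+1,2n-p-1)$ if $n\leqslant p<2n-1$. It equals $(p+1,p-1,2n-2p)$ if $2n/3<p<n$, and begins with $(p+1,p,p)$ otherwise.
\end{itemize}

\subsection{When $\fg$ is of type C}
Here $\fg^\sharp=\mathfrak{so}_{2n+1}$, and the distinguished orbits have distinct odd parts. The walls are $z_i\pm z_j\in\Z$ and $2z_i\in\Z$, and the two points have coordinates $i/2p$ and $(i-\frac12)/q$. If the classes of $\frac12$ and $0$ have sizes $l\geqslant l'$, they give the partition $(2^{2l'},1^{2l-2l'+1})$. The other classes contribute as before.

Put $m=2p-1$ for $\bO_+$, and $m=q$ for $\bO_-$. The orbit is regular if $m>2n$, equals $(m,2n-m,1)$ if $n<m<2n$, and has two equal largest parts if $m\leqslant n$.

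\subsection{When $\fg$ is of type $F_4$}
An orbit is distinguished if and only if $\dim\cB_e\in\{0,1,2,4\}$. For $p=1,\dots,8$ we have $N_+=16,7,4,3,2,1,1,1$. For $q=1,3,\dots,11$ we have $N_-=24,6,4,2,1,1$. For larger $p$ and $q$ these numbers vanish.

\subsection{When $\fg$ is of type $G_2$}
An orbit is distinguished if and only if $\dim\cB_e\leqslant1$. For $p=1,2,3$ we have $N_+=3,1,1$. For $q=1,2,4,5$ we have $N_-=6,2,1,1$. For larger $p$ and $q$ these numbers vanish.

\end{document}
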